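\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\L{{\bf L}}
\def\R{{\mathbb R}}
\def\x{{\bf x}}
\def\ve{\varepsilon}
\def\C{{\cal C}}
\def\J{{\cal J}}
\def\cL{{\cal L}}
\def\cP{{\cal P}}
\def\cR{{\cal R}}
\def\B{{\cal B}}
\def\M{{\cal M}}
\def\cH{{\cal H}}
\def\TV{{\rm TV}}
\def\bel{\begin{equation}\label}
\def\eeq{\end{equation}}
\def\step#1{\medskip\noindent{\bf #1.}}
\def\qed{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{\bf The Maximum Principle for BV Solutions\\ to Controlled Balance Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Pontryagin maximum principle for entropy solutions of controlled balance laws, with no hypothesis on the wave pattern of the optimal solution. It applies to scalar equations with an arbitrary smooth flux in any number of space dimensions, and to strictly hyperbolic systems in one dimension with genuinely nonlinear or linearly degenerate fields and small total variation. The adjoint equations are written as balance laws that make sense for every BV solution. They yield the usual adjoint equations and shock conditions wherever the solution is piecewise smooth.

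For a scalar convex flux, an adjoint state is computed explicitly along generalized characteristics, also when shocks meet at the terminal time. An example shows that the classical terminal conditions can be false in this situation.
\end{abstract}

\section{Introduction}
\label{s:1}

Consider a controlled balance law
\bel{eq}
u_t+\sum_{i=1}^d f_i(u)_{x_i}~=~g\bigl(t,x,u,\alpha(t)\bigr),\qquad u(0,x)=\bar u(x),\qquad (t,x)\in Q\doteq[0,T]\times\R^d,
\eeq
where $u\in\R^n$ and the control $\alpha:[0,T]\to U$ is measurable. Given the functionals
$$
J_\ell[\alpha]~\doteq~\int_0^T\!\!\int\Phi_\ell\bigl(t,x,u(t,x),\alpha(t)\bigr)\,dx\,dt+\int\Psi_\ell\bigl(x,u(T,x)\bigr)\,dx,\qquad \ell=0,\dots,N,
$$
we study the problem
\bel{min}
\hbox{minimize}\quad J_0[\alpha]\qquad\hbox{subject to}\qquad J_\ell[\alpha]=c_\ell,\quad \ell=1,\dots,N.
\eeq
The case $N=0$, with no constraints, is included.

Once shocks appear, the solution is no longer an $\L^1$-differentiable function of the control. For this reason, the known versions of the maximum principle assume that the optimal solution has a simple, structurally stable pattern of shocks. Bressan and Nguyen \cite{BN} asked whether this assumption holds at least generically, and found that it does not. For an open set of data, two shocks of the optimal solution meet exactly at time $T$. They concluded that new necessary conditions were required. Here we prove a maximum principle that holds for {\it every} optimal solution, under the following hypotheses on the data.

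\begin{itemize}
\item[{\bf (A1)}] {\it The set $U\subset\R^m$ is compact, and $\bar u\in\L^1\cap\L^\infty\cap BV$. The functions $f_i,g,\Phi_\ell,\Psi_\ell$ are smooth, $g$ is bounded, and $g,\Phi_\ell,\Psi_\ell$ vanish for $|x|\ge R$.}
\item[{\bf (A2)}] {\it One of the following cases occurs.

{\rm (I)} The equation is scalar: $n=1$ and $d\geq 1$.

{\rm (II)} One has $d=1$, the system is strictly hyperbolic near $u=0$, and each field is genuinely nonlinear or linearly degenerate. Moreover, for a small $\delta=\delta(f,R)>0$,}
\bel{small}
\TV(\bar u)+\int_0^T\sup_{\omega\in U}\bigl\|g(t,\cdot,\cdot,\omega)\bigr\|_{\C^1}\,dt~\le~\delta.
\eeq
\end{itemize}
In case (I), entropy solutions are meant in the sense of Kruzhkov. In case (II), they are weak solutions, continuous from $[0,T]$ into $\L^1$, with small total variation, whose approximate jumps satisfy the Lax inequalities.

The first task is to give a meaning to the adjoint equation. Fix a control and its solution $u$, and drop $\alpha(t)$ from the notation. Write $\x=(x_0,\dots,x_d)=(t,x)$, $f_0(u)=u$ and $A_j=Df_j$. Repeated indices $i$ are summed from $1$ to $d$, and repeated indices $j,k$ from $0$ to $d$. Let $\Sigma_u$ be the jump set of $u$, with traces $u^\pm$ and unit normal $\nu$ pointing toward the side of $u^+$. For a locally bounded Borel function $b(\x,v)$, Vol'pert's average \cite{V} is
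$$
\widehat b(\x)~\doteq~\int_0^1 b\bigl(\x,\,u^-+s(u^+-u^-)\bigr)\,ds,
$$
where $u^\pm=u(\x)$ outside $\Sigma_u$. We write $b\,D_ju$ for the measure $\widehat b\,D_ju$. If there are several factors, they are multiplied first and averaged afterwards. We also set
$$
D_j\{b\}~\doteq~\partial_jb\,d\x+b_u\,D_ju,\qquad\qquad e~\doteq~D_0u-g\,d\x .
$$
In case (I) we choose $\nu$ so that $u^-<u^+$. The entropy condition then reads
\bel{chi}
\chi(\x,v)~\doteq~\nu_j\bigl(f_j(v)-f_j(u^-)\bigr)~\ge~0\quad\hbox{for}~v\in[u^-,u^+],\qquad\chi(\x,u^\pm)=0.
\eeq

\begin{definition}\label{d:1}
An {\bf adjoint state} along $u$, for the costs $\Phi,\Psi$, is a bounded Borel function $p(\x,v)$, with values in the row vectors of $\R^n$, that has the following properties.
\begin{itemize}
\item[(a)] For $\cH^d$-a.e.~$\x\in\Sigma_u$, the function $p(\x,\cdot)$ is a.e.~constant on each connected component of $\{v\in[u^-,u^+];~\chi(\x,v)>0\}$ in case {\rm (I)}, and on the segment joining $u^-$ to $u^+$ in case {\rm (II)}.
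\item[(b)] For every $\R^n$-valued $\phi(\x,v)\in\C^\infty_c$ that vanishes near $t=0$,
\bel{ad1}
\int_Q p\,\bigl(D_j\{A_j\phi\}-g_u\phi\,d\x\bigr)~=~\int_Q\Phi_u\phi\,d\x+\int_{\{t=T\}}\Psi_u\phi\,dx .
\eeq
\item[(c)] In the sense of distributions, for $i=1,\dots,d$ one has
\bel{ad2}
\partial_j\bigl(pA_jD_iu\bigr)~=~p\,g_{x_i}-\Phi_uD_iu,\qquad\qquad p\,D_iu\big|_{t=T}~=~\Psi_u\,D_iu(T,\cdot),
\eeq
and moreover
\bel{ad3}
\partial_j\bigl(pA_j\,e\bigr)~=~-(\Phi_u+p\,g_u)\,e-p\,D_i\{A_ig\}.
\eeq
\end{itemize}
\end{definition}

The terminal condition in (\ref{ad2}) is the boundary term in the weak formulation, with averages taken across the jumps of $u(T,\cdot)$. By (a), one can think of $p$ as a function of $(t,x)$ alone, except on composite scalar shocks. Equation (\ref{ad1}) is a weak form of the classical adjoint equation. Equations (\ref{ad2}) and (\ref{ad3}) are the balances of momentum and energy for the pair $(u,p)$. They are redundant for smooth solutions. In the presence of shocks they govern the evolution of $p$ along each shock and through interaction points.

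\begin{theorem}\label{t:1}
Assume {\bf (A1)}--{\bf (A2)}. Let $\alpha^*$ be an optimal control for (\ref{min}), and let $u^*$ be its entropy solution. Then there exist a unit vector $\lambda=(\lambda_0,\dots,\lambda_N)$ with $\lambda_0\ge0$, and an adjoint state $p$ along $u^*$ for the costs $\Phi=\sum\lambda_\ell\Phi_\ell$, $\Psi=\sum\lambda_\ell\Psi_\ell$, such that for a.e.~$t\in[0,T]$
\bel{pmp}
\alpha^*(t)~\in~\mathop{\rm argmin}_{\omega\in U}\int\Big(p\,g\bigl(t,x,u^*(t,x),\omega\bigr)+\Phi\bigl(t,x,u^*(t,x),\omega\bigr)\Big)\,dx .
\eeq
In particular, $\lambda_0=1$ when there are no constraints.
\end{theorem}

This is deduced from a sensitivity formula valid at every control. By a {\bf source} we mean a bounded function $h(t,x,u)$ that vanishes for $|x|\ge R$, is measurable in $t$, and is smooth in $(x,u)$ with locally bounded derivatives.

\begin{theorem}\label{t:2}
Assume {\bf (A1)}--{\bf (A2)}. Let $u$ be the solution corresponding to any control $\alpha$. For costs $\Phi,\Psi$ as in {\bf (A1)}, set
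$$\J(w)~\doteq~\int_Q\Phi\bigl(\x,w(\x),\alpha(t)\bigr)\,d\x+\int\Psi\bigl(x,w(T,x)\bigr)\,dx.$$
For $K$ large enough, the set $\cP$ of adjoint states along $u$ with $|p|\le K$ is nonempty, and has the following property. If $h$ is any source and $u^\ve$ solves (\ref{eq}) with right hand side $g+\ve h$, then
\bel{sens}
\min_{p\in\cP}\int_Qp\,h\,d\x~\le~\liminf_{\ve\to0+}\frac{\J(u^\ve)-\J(u)}\ve~\le~\limsup_{\ve\to0+}\frac{\J(u^\ve)-\J(u)}\ve~\le~\max_{p\in\cP}\int_Qp\,h\,d\x .
\eeq
\end{theorem}

Differentiability of the cost therefore follows from uniqueness for a {\it linear} problem. In general adjoint states are not unique. For instance, when two shocks meet at time $T$, (\ref{ad2}) imposes just one relation on the two terminal values of $p$. The remaining parameter acts as a Lagrange multiplier for the condition that the shocks meet. It cannot be fixed in advance.

\begin{proposition}\label{p:1}
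For every $\theta\in\,]0,1[$ there is an unconstrained problem for Burgers' equation whose unique optimal solution has two shocks meeting at time $T$, with the following property. Condition (\ref{pmp}) fails if the terminal value $p=[\Psi]/[u]$ is computed across the merged shock. It also fails if this value is computed across each incoming shock. It holds for the convex combination of these two choices with weights $1-\theta$ and $\theta$.
\end{proposition}

At other degenerate points, such as triple interactions before time $T$, Definition~\ref{d:1} may leave more freedom than necessary. In the setting of \cite{BN} we can say more. Let $n=d=1$ and $f''\ge c_0>0$, and let $\bar u$ be Lipschitz. Denote by $X(t,y)$ the forward generalized characteristic starting at $y$, and by $(\gamma,v)(t,y)$ the solution of
\bel{char}
\dot\gamma=f'(v),\qquad\dot v=g(t,\gamma,v),\qquad\qquad\gamma(0)=y,\qquad v(0)=\bar u(y).
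\eeq
Let $C(t)$ be the closed set of points $y$ that have no neighborhood on which $X(t,\cdot)$ is constant, and put $C(t-)\doteq\bigcap_{s<t}C(s)$. The points of $C(T-)\setminus C(T)$ label the characteristics that are enclosed by a shock exactly at time $T$. For a closed set $C$ with
\bel{CC}
C(T)~\subseteq~C~\subseteq~C(T-),
\eeq
let $y_C^-\le y\le y_C^+$ be the points of $C$ nearest to $y$ on each side. Define
$$
\pi_C(y)~\doteq~\int_0^1\Psi_u\Big(X(T,y),~s\,v(T,y_C^-)+(1-s)\,v(T,y_C^+)\Big)\,ds,
$$
and let $\Pi\subset\L^\infty(\R)$ be the weak$^*$ closed convex hull of these functions. To each $\pi\in\Pi$ we associate the function $p$ defined a.e.~by
\bel{P}
p\bigl(t,X(t,y)\bigr)=P(t,y),\qquad\partial_tP=-\widehat{g_u}\,P-\widehat{\Phi_u},\qquad P(T,y)=\pi(y).
\eeq
Here the averages are taken between the values $u(t,X(t,y)\pm)$.

\begin{theorem}\label{t:3}
In addition to {\bf (A1)}, let $n=d=1$, $N=0$, $f''\ge c_0>0$, and let $\bar u$ be Lipschitz.
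\begin{itemize}
\item[(i)] At every control, (\ref{sens}) holds with $\cP$ replaced by the set of functions (\ref{P}), $\pi\in\Pi$. In particular, if $\Psi=0$ or $C(T-)=C(T)$, then $p$ is uniquely determined and the difference quotient converges to $\int_Q p\,h\,d\x$.
\item[(ii)] Every optimal control satisfies (\ref{pmp}), with $p$ given by (\ref{P}) for some $\pi\in\Pi$.
\end{itemize}
\end{theorem}

If the only interaction at time $T$ is between two shocks, as in the example of \cite{BN}, exactly two sets satisfy (\ref{CC}), and $\Pi$ is a segment. It was also suggested in \cite{BN} that a running cost should be differentiable at an optimal control if the solution has finitely many shocks. By (i), no such condition is needed.

A maximum principle for systems was first proved by Bressan and Marson \cite{BM1} and was developed by Bressan and Shen \cite{BS}. These papers use the shift differentials of \cite{BM2}, and concern piecewise regular solutions with finitely many shocks. For scalar convex laws, Bouchut and James \cite{BJ1,BJ2} introduced reversible adjoint solutions and studied the weak differentiability of the flow. Ulbrich \cite{U1,U2} obtained the gradient formula corresponding to (\ref{P}), with nondegeneracy assumptions on the shocks at time $T$ only. Recent work of Breitkopf and Ulbrich \cite{BU} treats the generalized Riemann problem for systems. In several space dimensions, see Lecaros and Zuazua \cite{LZ} for the adjoint equations on a regular shock, and \cite{DHKM} for a recent sensitivity calculus. We are not aware of an earlier maximum principle for arbitrary BV solutions, in either case (I) or case (II).

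Our proof does not differentiate the solution operator. We deform the graph of $u$ by a diffeomorphism close to the identity. The result is not a solution, but both its cost and its residual can be differentiated. By $\L^1$ stability, its distance from $u^\ve$ is bounded by the residual, and the adjoint state is obtained from this inequality by convex duality. The argument combines two classical ideas: inner variations, which lead to Noether's conservation laws, and exact penalization \cite{C}. For systems, the required error bound is a quantitative version of the uniqueness theorem of Bressan and De Lellis \cite{BDL}, whose scheme of proof we follow.

Section~\ref{s:2} derives Theorem~\ref{t:1} from Theorem~\ref{t:2}. The latter is proved in Section~\ref{s:3}, by means of an error estimate established in Section~\ref{s:4}. Section~\ref{s:5} treats convex fluxes. In Section~\ref{s:6} we recover the usual adjoint conditions at shocks and prove Proposition~\ref{p:1}.

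\section{Proof of Theorem~\ref{t:1}}
\label{s:2}

In this section Theorem~\ref{t:2} is taken for granted. Its proof also shows that $\cP$ is convex and compact in a weak$^*$ topology for which the maps $p\mapsto\int_Q p\,h\,d\x$ are continuous. We need the following facts about the Cauchy problem. Let $\Delta\doteq\{\theta\in[0,1]^r;~\sum_\kappa\theta_\kappa\le1\}$.

\begin{lemma}\label{l:wp}
Let $g,h_1,\dots,h_r$ be sources. In case {\rm (II)}, let $g$ and each $g+h_\kappa$ satisfy (\ref{small}) with $2\delta$ in place of $\delta$. For each measurable $\theta:[0,T]\to\Delta$, the Cauchy problem with right hand side $g+\sum_\kappa\theta_\kappa(t)h_\kappa$ has a unique entropy solution $u^\theta$. These solutions are uniformly bounded, and
\bel{wp}
\TV\bigl(u^\theta(t)\bigr)\le C,\qquad\qquad\bigl\|u^\theta(t)-u^{\theta'}(t')\bigr\|_{\L^1}\le C\bigl(|t-t'|+\|\theta-\theta'\|_{\L^1}\bigr).
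\eeq
The map $\theta\mapsto u^\theta$ is continuous from the weak$^*$ topology into $\C([0,T];\L^1_{loc})$.
\end{lemma}

In case (I) this follows from Kruzhkov's estimates \cite{K}. For the last statement one uses Helly's theorem and passes to the limit in the entropy inequalities. Case (II) is treated in Step~5 of Section~\ref{s:4}.

As in the classical theory \cite{W}, we combine relaxation with a fixed point argument.

\step1 Fix controls $\beta_1,\dots,\beta_r$, and set
$$h_\kappa\doteq g(\cdot,\beta_\kappa)-g(\cdot,\alpha^*),\qquad\qquad\varphi_{\ell\kappa}\doteq\Phi_\ell(\cdot,\beta_\kappa)-\Phi_\ell(\cdot,\alpha^*).$$
Let $\J_\ell$ and $\cP_\ell$ be as in Theorem~\ref{t:2}, for the control $\alpha^*$ and the costs $\Phi_\ell,\Psi_\ell$. For measurable $\theta:[0,T]\to\Delta$, define ${\bf J}(\theta)\in\R^{1+N}$ by
$$
{\bf J}_\ell(\theta)~\doteq~\J_\ell(u^\theta)+\sum_\kappa\int_Q\theta_\kappa\,\varphi_{\ell\kappa}(\x,u^\theta)\,d\x .
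$$
If $\theta$ takes its values at the vertices of $\Delta$, this is the cost vector of an ordinary control.

Given a constant $\theta\in\Delta$, divide $[0,T]$ into $q$ equal intervals. On each of them let $\theta^{(q)}$ equal the $\kappa$-th unit vector during a fraction $\theta_\kappa$ of the time, for $\kappa=1,\dots,r$ in turn, and let it equal $0$ afterwards. By (\ref{wp}), the map $\theta\mapsto{\bf J}(\theta^{(q)})$ is continuous. If $\theta_q\to\theta$, then $(\theta_q)^{(q)}\to\theta$ weakly$^*$. Hence, by Lemma~\ref{l:wp},
\bel{chat}
\lim_{q\to\infty}{\bf J}(\theta^{(q)})~=~{\bf J}(\theta)\qquad\hbox{uniformly for}~\theta\in\Delta.
\eeq

\step2 Let $\M$ be the compact convex set of matrices with entries
$$
M_{\ell\kappa}~=~\int_Q\bigl(p_\ell\,h_\kappa+\varphi_{\ell\kappa}\bigr)(\x,u^*)\,d\x,\qquad\quad p_\ell\in\cP_\ell .
$$
The rows are chosen independently, so $\M\theta$ is a product of intervals. By (\ref{sens}),
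\bel{dist}
\lim_{\ve\to0+}{\rm dist}\left(\frac{{\bf J}(\ve\theta)-{\bf J}(0)}\ve,~\M\theta\right)~=~0\qquad\hbox{for each}~\theta\in\Delta.
\eeq
The convergence is uniform, because these distances are uniformly Lipschitz in $\theta$.

\step3 We claim that there exist $M\in\M$ and a unit vector $\lambda$ with $\lambda_0\ge0$, such that $\lambda M\theta\ge0$ for all $\theta\in\Delta$.

If not, by compactness there is $\rho>0$ such that $\min_{\theta}\lambda M\theta\le-2\rho$ for all such $\lambda$ and all $M$. Let ${\bf e}_0=(1,0,\dots,0)$. By separation, each closed convex set $M\Delta+\R_+{\bf e}_0$ contains the closed ball of radius $2\rho$ about the origin. Using (\ref{dist}) and (\ref{chat}), choose first $\ve$ and then $q$ so that the continuous map
$$G(\theta)~\doteq~\ve^{-1}\Big({\bf J}\bigl((\ve\theta)^{(q)}\bigr)-{\bf J}(0)\Big)$$
satisfies ${\rm dist}(G(\theta),\M\theta)\le\rho$ on $\Delta$. Let ${\rm pr}$ be the projection on the closed ball of radius $\rho$. To each $(\theta,M)\in\Delta\times\M$ associate the set of all $(\theta',M')\in\Delta\times\M$ such that
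$$
M\theta'+{\rm pr}\bigl(G(\theta)-M\theta\bigr)~\in~]-\infty,-\rho]\,{\bf e}_0,\qquad\qquad\bigl|G(\theta)-M'\theta\bigr|\le\rho .
$$
This multifunction has closed graph and nonempty convex values. By Kakutani's theorem it has a fixed point, at which $G(\theta)\in\,]-\infty,-\rho]\,{\bf e}_0$. The corresponding ordinary control satisfies all the constraints and has a lower cost than $\alpha^*$. This contradiction proves the claim.

\step4 Let $H(t,\omega)$ be the integral in (\ref{pmp}), with $p=\sum\lambda_\ell p_\ell$. For a given control $\beta$, the inequality
\bel{int}
\int_0^T\Big(H\bigl(t,\beta(t)\bigr)-H\bigl(t,\alpha^*(t)\bigr)\Big)\,dt~\ge~0
\eeq
defines a closed subset of the compact space of all $(\lambda,p_0,\dots,p_N)$. By Step~3, any finite number of these subsets have a common point. Hence one choice of $(\lambda,p_0,\dots,p_N)$ satisfies (\ref{int}) for every $\beta$. By linearity, $p$ is an adjoint state for $\Phi,\Psi$. Now take $\beta=\omega$ on an arbitrary measurable set and $\beta=\alpha^*$ elsewhere, with $\omega$ in a countable dense subset of $U$. This gives (\ref{pmp}). \qed

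\section{Proof of Theorem~\ref{t:2}}
\label{s:3}

The control is now fixed, so $g$ and $\Phi$ are only measurable in $t$. By (\ref{wp}),
\bel{marg}
|Du|(E\times\R^d)~\le~C\,{\rm meas}(E)\qquad\hbox{for every Borel set}~E\subseteq[0,T].
\eeq

\step1 A {\bf test field} is a pair $\Xi=(\xi,\phi)$, where $\xi(\x)\in\R^{1+d}$ and $\phi(\x,v)\in\R^n$ are smooth, have compact support, and vanish near $t=0$. We also require that $\xi_0$ vanish near $t=T$. Set
\bel{ab}
\begin{array}{l}
\psi~\doteq~\phi+\xi_0\,g,\qquad\qquad a_k~\doteq~(A_k\psi)_u-(\partial_j\xi_k)A_j,\\[2mm]
b~\doteq~A_j\bigl(\partial_j\phi+g\,\partial_j\xi_0\bigr)+\xi_0A_i\,g_{x_i}-\xi_i\,g_{x_i}-g_u\psi,
\end{array}
\eeq
and define the linear maps
$$
\begin{array}{l}
\cL\Xi~\doteq~a_k\,D_ku+b\,d\x,\\[2mm]
\displaystyle\J'\Xi~\doteq~\int_Q\Phi_u\bigl(\psi\,d\x-\xi_jD_ju\bigr)+\int_{\{t=T\}}\Psi_u\bigl(\phi\,dx-\xi_iD_iu(T,\cdot)\bigr).
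\end{array}
$$
The three equations (\ref{ad1})--(\ref{ad3}) together are equivalent to
\bel{weak}
\int_Qp\,\cL\Xi~=~\J'\Xi\qquad\hbox{for every test field}~\Xi.
\eeq
Indeed, the choice $\xi=0$ gives (\ref{ad1}). The choice $\phi=0$, $\xi_0=0$ gives (\ref{ad2}). If only $\xi_0$ is nonzero, then
$$\cL\Xi=-(\partial_j\xi_0)A_je+\xi_0\bigl(g_ue+D_i\{A_ig\}\bigr),\qquad\qquad\J'\Xi=-\int_Q\xi_0\Phi_u\,e,$$
and we obtain (\ref{ad3}).

Let ${\bf m}$ be the measure on $Q\times\R^n$ defined by $\int\varphi\,d{\bf m}=\int\widehat\varphi\,(d\x+d|Du|)$. Let $\B$ be the set of all $p$ in the unit ball of $\L^\infty({\bf m})$ that satisfy condition (a) of Definition~\ref{d:1}. This set is convex and symmetric. It is also weak$^*$ compact, because (a) is an orthogonality condition. In case (II), it means that $p$ annihilates the bounded functions supported over $\Sigma_u$ whose mean on each segment is zero. In case (I), it means that
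$$
\int_E\int_{u^-}^{u^+}p\;\partial_v\bigl(\chi(\x,v)\,c(v)\bigr)\,dv\,d\cH^d~=~0
$$
for all Borel sets $E\subseteq\Sigma_u$ and all polynomials $c$. Here we use the fact that $\partial_v(\chi c)=0$ a.e.~on $\{\chi=0\}$. We write
$$\|\cL\Xi-h\|_*~\doteq~\max_{p\in\B}\int_Qp\,(\cL\Xi-h\,d\x).$$

\step2 Given a test field and a small $\ve>0$, define the deformed function $z^\ve$ by
\bel{z}
z^\ve\bigl(Y^\ve(\x)\bigr)~=~V^\ve\bigl(\x,u(\x)\bigr),
\eeq
where
$$
Y^\ve(\x)\doteq\x+\ve\xi(\x),\qquad\quad V^\ve(\x,v)\doteq v+\ve\phi(\x,v)+\int_t^{t+\ve\xi_0(\x)}g(s,x,v)\,ds .
$$
The map $Y^\ve$ is a diffeomorphism of $Q$, and $z^\ve(0)=\bar u$. The integral term compensates for the lack of regularity of $g$ in time. Both $V^\ve$ and $V^\ve_v$ are locally Lipschitz. The quotient $(V^\ve-v)/\ve$ and its $v$-derivative are locally bounded, uniformly in $\ve$. By Lebesgue's theorem, for a.e.~$t$ they converge to $\psi$ and $\psi_u$, locally uniformly in $(x,v)$. By (\ref{marg}), the exceptional times can be neglected for the measure $|Du|$ as well.

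The main estimate is the following. Its proof is postponed to Section~\ref{s:4}.

\begin{lemma}\label{l:key}
There is a constant $C$, independent of the test field $\Xi$ and of the source $h$, such that
$$
\limsup_{\ve\to0+}~\frac1\ve\,\mathop{\rm ess\,sup}_{t\in[0,T]}\bigl\|z^\ve(t)-u^\ve(t)\bigr\|_{\L^1}~\le~C\,\|\cL\Xi-h\|_*\,.
$$
\end{lemma}

Since $\xi_0=0$ near $t=T$, the map $t\mapsto z^\ve(t)\in\L^1$ is continuous there. Thus the lemma also controls the distance at time $T$.

\step3 We claim that
\bel{dJ}
\J(z^\ve)~=~\J(u)+\ve\,\J'\Xi+o(\ve).
\eeq
Assume first that $\Phi$ is smooth in $t$. After a change of variables, the running cost of $z^\ve$ becomes $\int_Q\Phi(Y^\ve,V^\ve)\det DY^\ve\,d\x$. Its derivative at $\ve=0$ is
$$
\int_Q\bigl(\Phi_u\psi+\xi_j\,\partial_j\Phi+\Phi\,\partial_j\xi_j\bigr)\,d\x~=~\int_Q\Phi_u\bigl(\psi\,d\x-\xi_jD_ju\bigr),
$$
by the chain rule in BV \cite[Theorem 3.96]{AFP}. The same computation on the hyperplane $\{t=T\}$ applies to the terminal cost.

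For general $\Phi$, observe that $\|z^\ve(t)-u(t)\|_{\L^1}\le C\ve$ for a.e.~$t$. Indeed, $V^\ve$ changes the values of $u$ by $O(\ve)$ on a bounded set. The displacement in space contributes $O(\ve)\,\TV(u(t))$. The displacement in time contributes at most $C\,|D_0u|([t-C\ve,t+C\ve]\times\R^d)$, which is $O(\ve)$ by (\ref{marg}). The difference quotients of the running cost are therefore bounded by $C\int_0^T\sup_{x,v}|\Phi_u|\,dt$, with $v$ ranging in a bounded set. The corresponding part of $\J'\Xi$ obeys the same bound. Mollifying $\Phi$ in time, we obtain (\ref{dJ}).

\step4 By (\ref{dJ}) and Lemma~\ref{l:key}, there is a constant $K$ such that, for all $\Xi$ and $h$,
\bel{pen}
\limsup_{\ve\to0+}\left|\frac{\J(u^\ve)-\J(u)}\ve-\J'\Xi\right|~\le~K\,\|\cL\Xi-h\|_*\,.
\eeq
The difference quotient does not depend on $\Xi$. Its upper limit is finite, and is at most
$$
\inf_\Xi~\max_{p\in K\B}\left\{\int_Qp\,h\,d\x+\J'\Xi-\int_Qp\,\cL\Xi\right\}.
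$$
The expression in braces is affine in $\Xi$. It is affine and continuous in $p$, on a compact convex set. By the minimax theorem \cite{Fan}, the infimum and the maximum can be interchanged. The infimum over $\Xi$ equals $\int_Q p\,h\,d\x$ if $p$ satisfies (\ref{weak}), and equals $-\infty$ otherwise. Hence $\cP$ is nonempty and the last inequality in (\ref{sens}) holds. The first one follows from (\ref{pen}) in the same way. Finally, $\cP$ is a closed convex subset of $K\B$, so it is weak$^*$ compact. \qed

\section{Proof of Lemma~\ref{l:key}}
\label{s:4}

Step 1 is common to both cases. Step 2 settles case (I), and Steps 3--7 settle case (II).

\step1 We compute the residual
$$\cR^\ve~\doteq~D_j\bigl(f_j(z^\ve)\bigr)-(g+\ve h)(\x,z^\ve)\,d\x .$$
Let $B_{jk}=\delta_{jk}-\ve\,\partial_j\xi_k+O(\ve^2)$ be the entries of the inverse transpose of $DY^\ve$. For any BV function $F$, the measure $D_jF$ is the push-forward under $Y^\ve$ of $\det(DY^\ve)\,B_{jk}D_k(F\circ Y^\ve)$. The chain rule applies to $f_j(V^\ve(\x,u))$, as one sees by mollifying $V^\ve$ in $\x$. Hence $\cR^\ve$ is the push-forward of $\det(DY^\ve)\,(a^\ve_kD_ku+b^\ve d\x)$, where
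$$
a_k^\ve\doteq B_{jk}A_j(V^\ve)\,V^\ve_v,\qquad\qquad b^\ve\doteq B_{jk}A_j(V^\ve)\,\partial_kV^\ve-(g+\ve h)(Y^\ve,V^\ve).
$$
By the properties of $V^\ve$ noted after (\ref{z}),
\bel{aeps}
\ve^{-1}\bigl(a^\ve_k-A_k\bigr)~\to~a_k\qquad\hbox{boundedly, for a.e.~$t$, locally uniformly in $(x,v)$.}
\eeq
Next, put $\Gamma^\ve\doteq g(t+\ve\xi_0,x,u)-g(t,x,u)$, where $u=u(t,x)$. This tends to zero in $\L^1(Q)$, as one checks by approximating $g$ with functions continuous in $t$. The same is true with $g$ replaced by $g_{x_i}$, $g_u$ or $h$. Consequently, up to errors which are $o(\ve)$ in $\L^1(Q)$,
$$
\begin{array}{rl}
\partial_0V^\ve&=~\Gamma^\ve+\ve\,(\partial_0\phi+g\,\partial_0\xi_0),\\[1mm]
\partial_iV^\ve&=~\ve\,(\partial_i\phi+g\,\partial_i\xi_0+\xi_0\,g_{x_i}),\\[1mm]
(g+\ve h)(Y^\ve,V^\ve)&=~g+\Gamma^\ve+\ve\,(\xi_ig_{x_i}+g_u\psi+h).
\end{array}
$$
Since $B_{j0}A_j(V^\ve)=I+O(\ve)$, the two terms containing $\Gamma^\ve$ cancel up to $o(\ve)$. Thus $b^\ve=-g+\ve(b-h)+o(\ve)$ in $\L^1(Q)$. Using the equation $A_kD_ku=g\,d\x$, we conclude that
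\bel{res}
\cR^\ve~=~\ve\,(Y^\ve)_\#\bigl(\cL\Xi-h\,d\x\bigr)+o(\ve)\qquad\hbox{in total variation.}
\eeq

\step2 Consider case (I). Let $\eta$ be any smooth convex function with $|\eta'|\le1$, and let $q_j'=\eta'f_j'$. We will find a positive measure $\mu^\ve$, independent of $\eta$, such that
\bel{ent}
D_j\bigl(q_j(z^\ve)\bigr)~\le~\eta'(z^\ve)\,(g+\ve h)(\x,z^\ve)\,d\x+\mu^\ve .
\eeq
Kruzhkov's doubling of variables \cite{K,BP} and Gronwall's lemma then give
\bel{kru}
\bigl\|z^\ve(t)-u^\ve(t)\bigr\|_{\L^1}~\le~e^{LT}\mu^\ve(Q)\qquad\hbox{for a.e.}~t.
\eeq
Here $L$ bounds $|g_u+\ve h_u|$ on the relevant range, and can be taken independent of $\Xi$ and $h$ once $\ve$ is small.

Outside the jump set $Y^\ve(\Sigma_u)$, the chain rule shows that we can take $\mu^\ve=|\cR^\ve|$. For $\x\in\Sigma_u$ define
$$
\chi^\ve(\x,v)\doteq\int_{u^-}^v\nu_k\,a_k^\ve(\x,w)\,dw,\qquad\qquad\chi^1(\x,v)\doteq\int_{u^-}^v\nu_k\,a_k(\x,w)\,dw .
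$$
Pull back the jump part of $D_j(q_j(z^\ve))$ and divide it by $\det DY^\ve$. Its density with respect to $\cH^d$ on $\Sigma_u$ is
$$
\int_{u^-}^{u^+}\eta'\bigl(V^\ve(\x,v)\bigr)\,\partial_v\chi^\ve\,dv~\le~\bigl|\chi^\ve(\x,u^+)\bigr|+2\max_{v\in[u^-,u^+]}\bigl(-\chi^\ve(\x,v)\bigr)~\doteq~\rho^\ve(\x).
$$
The inequality follows from an integration by parts, because $\eta'(V^\ve)$ is nondecreasing in $v$ and takes values in $[-1,1]$. Note that $\rho^\ve\ge0$, since $\chi^\ve(\x,u^-)=0$. On the jump set we therefore let $\mu^\ve$ be the push-forward of $\det(DY^\ve)\,\rho^\ve\,\cH^d$.

By (\ref{aeps}), for $\cH^d$-a.e.~$\x\in\Sigma_u$ one has $\chi^\ve=\chi+\ve\chi^1+o(\ve)$ uniformly in $v$. Moreover $|\chi^\ve-\chi|\le C\ve\,(u^+-u^-)$. By (\ref{chi}) it follows that $\rho^\ve\le C\ve\,(u^+-u^-)$, and that the points where $\chi^\ve\le0$ can accumulate only on the zero set of $\chi$. Hence
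$$
\limsup_{\ve\to0+}\frac{\rho^\ve(\x)}\ve~\le~3\max\Big\{|\chi^1(\x,v)|\,;~v\in[u^-,u^+],~\chi(\x,v)=0\Big\}.
$$
Let $v^*(\x)$ be the smallest point where this maximum is attained. It is a measurable function of $\x$. Over $\Sigma_u$, define $p(\x,v)={\rm sign}\,\chi^1(\x,v^*)$ for $v<v^*$, and $p=0$ for $v\ge v^*$. Outside $\Sigma_u$, let $p$ be the sign of the measure $\cL\Xi-h\,d\x$. Then $p\in\B$, because $\chi(\x,v^*)=0$. From (\ref{res}) and Fatou's lemma we get
$$
\limsup_{\ve\to0+}\frac{\mu^\ve(Q)}\ve~\le~3\int_Qp\,(\cL\Xi-h\,d\x)~\le~3\,\|\cL\Xi-h\|_*\,.
$$
Together with (\ref{kru}), this proves the lemma in case (I).

\step3 From now on we consider case (II). In Steps 3--5, $g$ denotes any source satisfying (\ref{small}) with $2\delta$ in place of $\delta$.

Let $S_t$ be the semigroup generated by $u_t+f(u)_x=0$ on functions of small total variation. Let $\hat\lambda$ be a strict upper bound for the absolute values of all wave speeds. We recall three estimates from \cite[Chapters 8 and 9]{B}:
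\bel{S1}
\int_a^b|S_tw-S_t\tilde w|\,dx~\le~C\int_{a-\hat\lambda t}^{b+\hat\lambda t}|w-\tilde w|\,dx,
\eeq
\bel{S2}
\int_{a-\hat\lambda t}^{a+\hat\lambda t}\Big|S_tw(x)-U^\sharp\Big(\frac{x-a}t\Big)\Big|\,dx~=~o(t),
\eeq
\bel{S3}
\int_{a+\hat\lambda t}^{b-\hat\lambda t}\bigl|S_tw-e^{-tA\partial_x}w\bigr|\,dx~\le~C\,t\cdot\TV\bigl(w;\,]a,b[\,\bigr)^2 .
\eeq
Here $U^\sharp$ is the self-similar solution of the Riemann problem with data $w(a\pm)$. Moreover, $e^{-tA\partial_x}$ is the solution operator of $w_t+Aw_x=0$, where $A=Df(w(\bar x))$ for some $\bar x\in\,]a,b[$.

We also use the Glimm functional $\Upsilon(w)$ and the stability functional $\Lambda(w,\tilde w)$ of \cite{BLY}, extended from piecewise constant functions by lower semicontinuity. They are equivalent to $\TV(w)$ and $\|w-\tilde w\|_{\L^1}$ respectively, and they do not increase along $S$; see \cite[Proposition 2.2]{CG}. Recall that $\Lambda=\sum_l\int|q_l|W_l\,dx$. The numbers $q_l(x)$ are the coordinates of $\tilde w(x)$ along the shock curves from $w(x)$. The bounded weights $W_l$ depend on the wave sizes in $w,\tilde w$ and on the sign of $q_l$.

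Consider a source step
$$E_{\tau,t}w\doteq w+\int_\tau^tg(s,\cdot,w)\,ds,\qquad\qquad\varrho\doteq\int_\tau^t\|g(s)\|_{\C^1}ds.$$
As in \cite{AG,CG}, one has
\bel{E}
\Upsilon(E_{\tau,t}w)\le\Upsilon(w)+C\varrho,\qquad\qquad\Lambda(E_{\tau,t}w,E_{\tau,t}\tilde w)\le(1+C\varrho)\,\Lambda(w,\tilde w).
\eeq
We recall the reason, which does not involve any regularity of $g$ in time. It suffices to consider piecewise constant approximations in $x$. If two states $w^\pm$ are shifted by vectors $c^\pm$ of size at most $\varrho$, the sizes of the waves connecting them change by $O(\varrho\,|w^+-w^-|+|c^+-c^-|)$. The same holds for the coordinates along shock curves \cite[Lemma 3.1]{CG}. Thus the total change in the wave sizes is $O(\varrho)$, and each $q_l$ changes by $O(\varrho)|w-\tilde w|$. The weight $W_l$ changes by $O(\varrho)$, unless $q_l$ changes sign. In that case $q_l$ itself is $O(\varrho)|w-\tilde w|$. This yields (\ref{E}).

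Set $F_{\tau,t}\doteq E_{\tau,t}\circ S_{t-\tau}$. By (\ref{E}), we can fix $\delta_1>0$, and then take $\delta\ll\delta_1$, so that the following holds. All compositions $F_{t_{l-1},t_l}\circ\cdots\circ F_{t_0,t_1}$ are defined on $\{\TV\le\delta_1\}$ and have a common Lipschitz constant in $\L^1$. When applied to $\bar u$, they produce functions with total variation at most $C\delta$. In the definition of entropy solution, small total variation means $\TV\le\delta_1$.

\step4 Let $z:[0,T]\to\L^1$ be Lipschitz continuous, with $z(0)=\bar u$ and $\TV(z(t))\le\delta_1$. Let $\cR\doteq z_t+f(z)_x-g(t,x,z)$. Assume that at $\cH^1$-a.e.~jump of $z$ the speed $\sigma$ satisfies $|\sigma|<\hat\lambda$, and
\bel{jump}
\int_{-\infty}^\sigma|U^\sharp-z^-|\,dy+\int_\sigma^{\infty}|U^\sharp-z^+|\,dy~\le~C\,\bigl|f(z^+)-f(z^-)-\sigma(z^+-z^-)\bigr|,
\eeq
where $U^\sharp$ solves the Riemann problem with left and right states $z^-,z^+$. We claim that every entropy solution $w$ with source $g$ and initial datum $\bar u$ satisfies
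\bel{err}
\bigl\|z(t)-w(t)\bigr\|_{\L^1}~\le~C\,|\cR|(Q)\qquad\hbox{for all}~t\in[0,T].
\eeq

Consider the uniformly bounded local errors
$${\cal E}_s^z(\tau)~\doteq~s^{-1}\bigl\|z(\tau+s)-F_{\tau,\tau+s}\,z(\tau)\bigr\|_{\L^1}.$$
Compare both $z$ and $w$ with the splitting scheme on the grid $t_l=t_0+ls$, by a telescoping sum. Averaging over $t_0\in[0,s]$ we obtain
$$
\bigl\|z(t)-w(t)\bigr\|_{\L^1}~\le~C\int_0^{T-s}\bigl({\cal E}^z_s+{\cal E}^w_s\bigr)\,d\tau+O(s).
$$
The function $w$ satisfies the same hypotheses as $z$, with zero residual. By Fatou's lemma, it thus suffices to show that
\bel{loc}
\int_0^T\limsup_{s\to0+}\,{\cal E}^z_s(\tau)\,d\tau~\le~C\,|\cR|(Q).
\eeq

The time marginal of $|\cR|$ has a bounded density $\rho(t)$. For a matrix $A$, disintegrate the measure $\mu^A\doteq|D_x(f(z)-Az)|$ as $\mu^A_t\,dt$. Almost every time $\tau$ has the following three properties.
\begin{itemize}
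\item It is a Lebesgue point of $\rho$ and of the map $t\mapsto g(t,\cdot,\cdot)\in\C^0$.
\item For every $A$, one has $s^{-1}\int_\tau^{\tau+s}\mu^A_t\,dt\to\mu^A_\tau$, weakly as measures on $[-\infty,\infty]$. This needs to be checked only for countably many matrices and test functions.
\item Each point $(\tau,x)$ is either a point of approximate continuity of $z$, or an approximate jump satisfying (\ref{jump}). Indeed, the remaining points form an $\cH^1$-null set \cite{AFP}.
\end{itemize}
The rescalings of $z$ about $(\tau,x)$ are uniformly Lipschitz in time with values in $\L^1$. Hence they converge in $\L^1_{loc}$ at each fixed time, and the states of the blow-up are $z(\tau,x\pm)$.

Fix such a time $\tau$ and a number $\eta>0$. Choose finitely many points that divide $\R$ into open intervals, on each of which $z(\tau)$ has variation at most $\eta$. With $G(t)\doteq g(t,\cdot,z(t))$, we have
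$$F_{\tau,\tau+s}\,z(\tau)~=~S_sz(\tau)+s\,G(\tau)+o(s)\qquad\hbox{in}~\L^1.$$
Let $a$ be a division point. By (\ref{S2}) and (\ref{jump}), the interval $|x-a|\le\hat\lambda s$ contributes to ${\cal E}^z_s(\tau)$ at most
\bel{c1}
C\,\bigl|[f(z)]-\sigma[z]\bigr|(\tau,a)+o(1).
\eeq
Next, let $]a,b[$ be one of the intervals, and choose $A$ as in (\ref{S3}). Consider the trapezoid
$${\cal T}_s~\doteq~\bigl\{\tau<t<\tau+s,~~a+\hat\lambda(t-\tau)<x<b-\hat\lambda(t-\tau)\bigr\}.$$
We apply Duhamel's formula to $z_t+Az_x=G+\cR-D_x(f(z)-Az)$. This gives
\bel{c2}
\int_{a+\hat\lambda s}^{b-\hat\lambda s}\bigl|z(\tau+s)-e^{-sA\partial_x}z(\tau)-sG(\tau)\bigr|\,dx~\le~C\bigl(|\cR|+\mu^A\bigr)({\cal T}_s)+o(s).
\eeq
Add to ${\cal T}_s$ the two adjacent open triangles of height $s$ with vertices $(\tau,a)$ and $(\tau,b)$, omitting those at infinity. By weak convergence, the union has $\mu^A$-measure at most $s\,\mu^A_\tau([a,b])+o(s)$. On the other hand, total variation is lower semicontinuous under blow-up. Hence the triangle at $a$ has measure at least $s\,\mu^A_\tau(\{a\})-o(s)$, and likewise at $b$. Subtracting, we find
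\bel{c3}
\limsup_{s\to0+}\,s^{-1}\mu^A({\cal T}_s)~\le~\mu_\tau^A\bigl(]a,b[\bigr)~\le~C\,\TV\bigl(z(\tau);\,]a,b[\,\bigr)^2 .
\eeq
We now combine (\ref{S3}) with (\ref{c1})--(\ref{c3}), and sum over all points and intervals:
$$
\limsup_{s\to0+}\,{\cal E}^z_s(\tau)~\le~C\Big(\rho(\tau)+\sum_x\bigl|[f(z)]-\sigma[z]\bigr|(\tau,x)+\eta\,\delta_1\Big).
$$
Let $\eta\to0$ and integrate in $\tau$. The integral of the sum is the mass of $|\cR|$ on the jump set. This proves (\ref{loc}), and hence (\ref{err}).

\step5 We can now prove Lemma~\ref{l:wp} in case (II). By Helly's theorem, a subsequence of the splitting approximations converges to a weak solution $w$, which is Lipschitz in time and has $\TV(w(t))\le C\delta$. Summing the effects of the source steps by means of (\ref{S1}), we get
\bel{tan}
\int_a^b\bigl|w(t)-S_{t-\tau}w(\tau)\bigr|\,dx~\le~C\,\|g\|_{\L^\infty}\,(t-\tau)\,(b-a+t-\tau).
\eeq
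By (\ref{S2}) and (\ref{tan}), the forward blow-up of $w$ at any approximate jump is the solution of a Riemann problem. Thus the jump is admissible, and $w$ is an entropy solution.

Uniqueness and (\ref{wp}) follow from (\ref{err}), taking for $z$ a second entropy solution, possibly with a different source. Finally, let $\theta_q\to\theta$ weakly$^*$. The solutions $u^{\theta_q}$ form a precompact set, and each limit is a weak solution with the limiting source that still satisfies (\ref{tan}). By uniqueness it equals $u^\theta$.

\step6 We return to $z^\ve$ and check the hypotheses of Step~4, starting with the bound on the total variation. The preimage under $Y^\ve$ of the line $\{t=\tau\}$ is a smooth graph $t=\vartheta_\tau(x)$. The slope and the total variation of $\vartheta_\tau$ are $O(\ve)$, so this graph is space-like.

Approximate $u$ by the splitting scheme on the grid $t_l=t_0+ls$, with $S$ replaced by front tracking and $g$ by a function piecewise constant in $x$. Evaluate the Glimm functional along the curve $t=\min\{\vartheta_\tau(x),r\}$, and let $r$ grow from $0$ to $T$. Between grid times, the list of fronts crossing this space-like curve changes only through interactions, so the functional does not increase \cite[Chapter 7]{B}. At $r=t_l$, the source step acts on the part of the curve where $\vartheta_\tau>t_l$. It also creates a jump of size at most $s\|g\|_{\L^\infty}$ at each boundary point of that part. As in (\ref{E}), the functional grows by at most
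$$
C\int_{t_{l-1}}^{t_l}\|g(t)\|_{\C^1}\,dt+C\,s\,\|g\|_{\L^\infty}\cdot\#\,\vartheta_\tau^{-1}(t_l),
$$
up to errors that vanish as the front tracking is refined.

By the coarea formula, the average over $t_0\in[0,s]$ of $\sum_ls\cdot\#\,\vartheta_\tau^{-1}(t_l)$ is $\TV(\vartheta_\tau)=O(\ve)$. To have such a bound for every $t_0$, replace $\xi_0$ in this argument by its piecewise affine interpolant in $x$ on a fine mesh. Then each $\vartheta_\tau$ is monotone on each mesh interval, and the sum is at most $\TV(\vartheta_\tau)+O(s)$. In particular, for small $s$ the functional stays in the range where the interaction estimates hold. The variation of the approximate solution along each graph is then at most $C\delta+O(\ve)+O(s)$, and the first two terms do not depend on the mesh.

Integrate this bound over $\tau$ in an arbitrary interval. Refine the front tracking, let $s\to0$, and finally refine the mesh. By lower semicontinuity, the variation of $u$ along the original graph is at most $C\delta+O(\ve)$ for a.e.~$\tau$. We also have $V^\ve_v=I+O(\ve)$, $\partial_xV^\ve=O(\ve)$ and $\partial_tV^\ve=O(1)$, the last two with bounded support in $x$. Therefore, for small $\ve$,
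$$\TV\bigl(z^\ve(\tau)\bigr)~\le~C\delta+O(\ve)~\le~\delta_1\qquad\hbox{for a.e.}~\tau.$$

The equation gives $|D_tu|\le C(|D_xu|+{\bf 1}_{|x|\le R}\,d\x)$. The transformation (\ref{z}) preserves this inequality, with larger $C$ and $R$. Hence $t\mapsto z^\ve(t)$ is Lipschitz in $\L^1$, and the bound on the variation holds at all times.

\step7 It remains to check (\ref{jump}). A jump $(u^-,u^+)$ of $u$ is a single admissible shock or contact discontinuity, say of family $\kappa$ and size $\omega$. The corresponding jump of $z^\ve$ has states with
$$z^-=u^-+O(\ve),\qquad\qquad z^+-z^-=\bigl(I+O(\ve)\bigr)(u^+-u^-),$$
and its speed $\sigma$ differs from the original one by $O(\ve)$. Let $z^-=w_0,w_1,\dots,w_n=z^+$ be the states in the solution of the new Riemann problem, and let $\omega_l$ be the wave sizes. These sizes are $\C^2$ functions of $(z^-,z^+-z^-)$ and vanish when the second argument does. It follows that
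$$|\omega_l-\delta_{l\kappa}\,\omega|~\le~C\ve\,|\omega|.$$
Thus, for $\ve$ small independently of the jump, the $\kappa$-wave is still a shock or a contact discontinuity. Call its speed $\sigma_\kappa$. If $\lambda_l,r_l$ are the eigenvalues and eigenvectors of $Df(0)$, then
$$
[f(z)]-\sigma[z]~=~\omega_\kappa(\sigma_\kappa-\sigma)\bigl(r_\kappa+O(\delta_1)\bigr)+\sum_{l\ne\kappa}\omega_l\,(\lambda_l-\lambda_\kappa)\bigl(r_l+O(\delta_1)\bigr).
$$
The vectors $r_l+O(\delta_1)$ are uniformly independent. So the norm of the left side controls
$|\omega_\kappa|\,|\sigma_\kappa-\sigma|+\sum_{l\ne\kappa}|\omega_l|$,
and this quantity controls the left side of (\ref{jump}). The constants depend only on $f$.

We can therefore apply (\ref{err}), with source $g+\ve h$, to $z^\ve$ and $u^\ve$. In case (II), $\|\cL\Xi-h\|_*$ is the total variation of the measure $\cL\Xi-h\,d\x$. The lemma now follows from (\ref{res}). \qed

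\section{Proof of Theorem~\ref{t:3}}
\label{s:5}

Write $f[a,b]\doteq\int_0^1f'(a+s(b-a))\,ds$, and similarly for $g$ and $\Phi$. We use the following standard facts \cite{D,U1}. The solutions satisfy $u_x\le C$, uniformly for the sources $g+\ve h$ with $|\ve|\le1$. A generalized characteristic has speed $f[u(t,X-),u(t,X+)]$ for a.e.~$t$. If $[y^-,y^+]$ is the level set $\{X(t,\cdot)=x\}$, then $u(t,x\pm)=v(t,y^\pm)$. Moreover, for $s<t$ one has $X(s,y^\pm)=\gamma(s,y^\pm)$, and $u(s,\cdot)$ is continuous at these points with values $v(s,y^\pm)$.

We also recall that a bounded field with $a_x\le C$ has a unique forward Filippov flow. This flow is Lipschitz continuous in all its arguments, and is stable under $\L^1_{loc}$ convergence of fields with uniform bounds \cite{F,BJ1}. We denote the flow of $f'(u)$ by $X(s;t,x)$.

\step1 Assume first that $\Psi=0$. Let $w^\ve\doteq(u^\ve-u)/\ve$ and $a^\ve\doteq f[u,u^\ve]$. Then $a^\ve_x\le C$, and the flow $X^\ve(s;t,x)$ of $a^\ve$ converges locally uniformly to $X(s;t,x)$. At {\it every} point $(t,x)$ define
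$$
u^\ve_L\doteq\max\bigl\{u(t,x-),u^\ve(t,x-)\bigr\},\qquad\quad u_R^\ve\doteq\min\bigl\{u(t,x+),u^\ve(t,x+)\bigr\},
$$
and set $b^\ve\doteq g[u_L^\ve,u^\ve_R]$, $c^\ve\doteq\Phi[u_L^\ve,u^\ve_R]$. With $h^\ve\doteq h(t,x,u^\ve)$, we have
$$
w^\ve_t+(a^\ve w^\ve)_x=b^\ve w^\ve+h^\ve,\qquad\qquad\frac{\J(u^\ve)-\J(u)}\ve=\int_Qc^\ve w^\ve\,d\x .
$$
For $\varphi\in\C^\infty_c$, the Lipschitz function $(t,x)\mapsto\varphi(X^\ve(s;t,x))$ is annihilated a.e.~by $\partial_t+a^\ve\partial_x$; see \cite{BJ1}. Using it as a test function, we find
$$
w^\ve(s)\,dx~=~\int_0^sX^\ve(s;t,\cdot)_\#\Big((b^\ve w^\ve+h^\ve)(t)\,dx\Big)\,dt .
$$
Since $b^\ve$ is a bounded Borel function, this Volterra equation has a unique solution among bounded families of finite measures, by Gronwall's lemma. One solution is obtained by transporting $h^\ve(t)\,dx$ along the flow with the weight $\exp\int_t^sb^\ve$. Therefore $\int_Qc^\ve w^\ve\,d\x=\int_Qp^\ve h^\ve\,d\x$, where
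\bel{pe}
p^\ve(t,x)~\doteq~\int_t^Tc^\ve\bigl(s,X^\ve(s;t,x)\bigr)\,\exp\left\{\int_t^sb^\ve\bigl(r,X^\ve(r;t,x)\bigr)\,dr\right\}ds .
\eeq

\step2 Fix $(t,x)$ and a sequence $\ve\to0$. Write $X(s)$ and $X^\ve(s)$ for the two trajectories starting at $(t,x)$. Let $u_L(s)$ and $u_R(s)$ be the left and right limits of $u(s,\cdot)$ at $X(s)$, and evaluate $u^\ve_L,u^\ve_R$ at $(s,X^\ve(s))$. We claim that
\bel{LR}
\int_t^T\bigl(|u_L^\ve-u_L|+|u^\ve_R-u_R|\bigr)\,ds~\to~0 .
\eeq
Below, $o(1)$ denotes bounded functions that tend to zero for each $s$. The one-sided bound on $u^\ve_x$ and the $\L^1$ convergence imply
$$u_R-o(1)~\le~u_R^\ve~\le~u_L^\ve~\le~u_L+o(1).$$
Suppose that $X^\ve(s)>X(s)$. Then $u(s,X^\ve\pm)=u_R+o(1)$. Hence $u^\ve_R=u_R+o(1)$, and
$$\dot X^\ve~\le~a^\ve(s,X^\ve-)~\le~f[u_R,u_L^\ve]+o(1).$$
On the other hand, $\dot X=f[u_R,u_L]$ and $\partial_bf[a,b]\ge c_0/2$. It follows that
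\bel{dd}
\frac d{ds}\,|X^\ve-X|~\le~-\frac{c_0}2\bigl(|u_L^\ve-u_L|+|u^\ve_R-u_R|\bigr)+o(1).
\eeq
The case $X^\ve<X$ is symmetric. On the set where $X^\ve=X$, the left side vanishes a.e. There we also have $u^\ve_L\ge u_L$ and $u_R^\ve\le u_R$, so (\ref{dd}) holds again. Integrating (\ref{dd}), we obtain (\ref{LR}).

By (\ref{pe}) and (\ref{LR}), $p^\ve$ converges boundedly to the function (\ref{P}) with $\pi=0$. This proves (i) when $\Psi=0$. The argument applies to any source $g$, and uses no regularity of $\Phi$ in time.

\step3 Let $\ve_q\to0$ and $s_q\to s>0$. A superscript $q$ will refer to the solution with source $g+\ve_qh$. After passing to a subsequence, the closed sets $C^q(s_q)$ converge to a set $C$ in the sense of Kuratowski. We claim that
\bel{kur}
C(s)~\subseteq~C~\subseteq~C(s-).
\eeq
If $X(s,\cdot)$ is not constant on an open interval, the same holds for $X^q(s_q,\cdot)$ when $q$ is large. This gives the first inclusion.

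For the second, let $y_q\in C^q(s_q)$ converge to $y$. Before time $s_q$, the flux of $u^q$ across the curve $\gamma^q(\cdot,y_q)$ is $f(v^q)-f'(v^q)v^q$. Pass to the limit in the integral balances on the two sides of this curve. The traces $u^\pm$ of $u$ along $\gamma(\cdot,y)$ then satisfy
$$f(u^\pm)-f'(v)\,u^\pm~=~f(v)-f'(v)\,v\qquad\hbox{for a.e.}~t<s.$$
By strict convexity, $u^\pm=v$. Hence $\gamma(\cdot,y)=X(\cdot,y)$. For a.e.~$t<s$, the two extremal backward characteristics from $(t,X(t,y))$ solve the ODE in (\ref{char}) with the same terminal data, so they coincide. Thus $y\in C(t)$. Since the sets $C(t)$ decrease, (\ref{kur}) follows.

Unless $y$ is one of the countably many endpoints of the gaps of $C$, the nearest points $y^\pm_{C^q(s_q)}$ converge to $y^\pm_C$. Therefore
\bel{tr}
u^q\bigl(s_q,X^q(s_q,y)\pm\bigr)~\to~v(s,y^\pm_C)\qquad\hbox{for a.e.}~y.
\eeq
If $C(s-)\ne C(s)$, then $s$ is the first time at which some open interval with rational endpoints ceases to meet $C(\cdot)$. Hence $C(s-)=C(s)$ for all but countably many $s$. Taking $s_q\equiv s$ in (\ref{tr}), we obtain
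\bel{tr2}
u^q\bigl(s,X^q(s,y)\pm\bigr)~\to~u\bigl(s,X(s,y)\pm\bigr)\qquad\hbox{for a.e.}~(s,y).
\eeq

\step4 Now let $\Psi$ be arbitrary. Replace the terminal cost by the running cost
$$\ve^{-2}\int_{T-\ve^2}^T\int\Psi\bigl(x,u(s,x)\bigr)\,dx\,ds .$$
By (\ref{wp}), this changes $\J(u^\ve)-\J(u)$ by $O(\ve^2)$. The modified cost of $u^{\ve'}$ is a Lipschitz function of $\ve'\in[0,\ve]$. By Steps 1--2, its right derivative is the average over $s\in[T-\ve^2,T]$ of $\int_Qp^{\ve',s}\,h(\x,u^{\ve'})\,d\x$. Here $p^{\ve',s}$ is given by the ODE in (\ref{P}) along $u^{\ve'}$, solved backward from the value $0$ at time $T$, with the amount $\widehat{\Psi_u}$ added at time $s$.

Choose $\ve'$ and $s$ so that the integral is not below its mean. We thus find sequences $\ve_q\to0$ and $s_q\to T$ such that
$$
\limsup_{\ve\to0+}\frac{\J(u^\ve)-\J(u)}\ve~\le~\lim_{q\to\infty}\int_0^T\!\!\int P^q(t,y)\,h\bigl(t,X^q,v^q\bigr)\,X^q_y\,dy\,dt,
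$$
where $P^q$ is the function $p^{\ve_q,s_q}$ written in the variables $(t,y)$. Along a subsequence, $C^q(s_q)$ converges to a set $C$ satisfying (\ref{CC}). By (\ref{tr}) and (\ref{tr2}), $P^q$ converges boundedly and a.e.~to the solution of (\ref{P}) with $\pi=\pi_C$. In addition, $X^q$ and $v^q$ converge locally uniformly, and $X^q_y\to X_y$ weakly$^*$. The limit is therefore $\int_Qp\,h\,d\x$, with $p$ corresponding to $\pi_C$. The lower bound is proved in the same way. This establishes (i).

The set $\Pi$ is convex and weak$^*$ compact, and $\int_Qp\,h\,d\x$ is a continuous affine function of $\pi$. Hence the argument of Section~\ref{s:2} applies with $\Pi$ in place of $\cP_0$, and gives (ii). \qed

\section{Adjoint states near shocks}
\label{s:6}

We first show that Definition~\ref{d:1} contains the usual adjoint equations. Let a relatively open set $\Omega\subset Q$ be divided by a $\C^{1,1}$ hypersurface $\Sigma$ into two parts $\Omega^\pm$. Assume that $u=u^\pm$ on $\Omega^\pm$, where $u^\pm$ and $\nabla_xu^\pm$ are Lipschitz on $\Omega$, and that the ranges of $u^+$ and $u^-$ have disjoint closures. In case (I), assume also that $\chi>0$ for $u^-<v<u^+$. By condition (a), an adjoint state then has a single value $p^\Sigma(\x)$ at a.e.~point of $\Sigma$. Square brackets will denote jumps across $\Sigma$.

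\begin{proposition}\label{p:2}
In this setting, every adjoint state is a weak solution of
\bel{r1}
\partial_jp\,A_j+p\,g_u+\Phi_u=0\quad\hbox{in}~\Omega^\pm,\qquad\qquad p=\Psi_u\quad\hbox{at}~t=T,
\eeq
\bel{r2}
(p^\pm-p^\Sigma)\,\nu_jA_j(u^\pm)=0\quad\hbox{on}~\Sigma,
\eeq
\bel{r3}
\partial_jp^\Sigma\,[f_j]+p^\Sigma[g]+[\Phi]=0\quad\hbox{on}~\Sigma,\qquad\qquad p^\Sigma[u]=[\Psi]\quad\hbox{at}~t=T.
\eeq
\end{proposition}

Only tangential derivatives occur in (\ref{r3}), because $\nu_j[f_j]=0$. In one space dimension, the scalar $p^\Sigma[u]$ is, up to sign, the variable dual to the shift of the shock in \cite{BM1,BS}.

\medskip\noindent{\bf Proof.} In (\ref{ad1}), take $\phi=\varphi(\x)$ for $v$ near the range of $u^+$, and $\phi=0$ near the range of $u^-$. This gives
$$
\int_{\Omega^+}\bigl(pA_j\partial_j\varphi-p\,g_u\varphi-\Phi_u\varphi\bigr)\,d\x+\int_\Sigma p^\Sigma\nu_jA_j(u^+)\,\varphi\,d\cH^d~=~\int_{\Omega^+\cap\{t=T\}}\Psi_u\varphi\,dx,
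$$
which is the weak form of (\ref{r1})--(\ref{r2}) on $\Omega^+$. The other side is treated in the same way.

By mollification, (\ref{weak}) remains valid for such $\phi$ when $\varphi$ is only Lipschitz. Given $\xi$, we can thus take $\phi=\xi_i\partial_iu^\pm-\xi_0\,\partial_i(f_i(u^\pm))$ for $v$ near the range of $u^\pm$. Then $\psi=\xi_j\partial_ju$ on $\Omega^\pm$, and the integrals over $\Omega^\pm$ in $\J'\Xi$ cancel. The absolutely continuous part of $\cL\Xi$ vanishes as well, because of the identities
$$\partial_j(A_j\partial_iu)=g_{x_i}+g_u\partial_iu,\qquad\qquad\partial_j(A_je)=-\partial_i(A_ig),$$
which hold in $\Omega^\pm$. Set $\zeta\doteq\xi_j\nu_j$ and $[f]\doteq([f_0],\dots,[f_d])$. On $\Sigma$, the density of $\cL\Xi$ is
$$
\nu_k\,\xi_j\,\partial_j[f_k]-\nu_k\,(\partial_j\xi_k)\,[f_j]~=~-\,{\rm div}_\Sigma\bigl(\zeta\,[f]\bigr)+\zeta\,[g].
$$
To check this, split $\xi$ into its normal and tangential parts, and use $\nu_j[f_j]=0$, $\partial_j[f_j]=[g]$, and the symmetry of the second fundamental form. Hence (\ref{weak}) becomes
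$$
\int_\Sigma\Big(p^\Sigma\,{\rm div}_\Sigma\bigl(\zeta[f]\bigr)-\zeta\,p^\Sigma[g]-\zeta\,[\Phi]\Big)\,d\cH^d~=~\int_{\Sigma\cap\{t=T\}}\frac{\zeta\,[\Psi]}{|(\nu_1,\dots,\nu_d)|}\,d\cH^{d-1}.
$$
This is the weak form of (\ref{r3}). \qed

\begin{remark}
{\rm Let $d=1$. Suppose that finitely many such shocks $x=x_l(t)$ arrive at a point $(\tau,\bar x)$, and that $u$ is uniformly Lipschitz in the regions they bound. By (\ref{r3}), the quantity $p^\Sigma[u]$ is Lipschitz along each shock, and has a limit $P_l$ as $t\to\tau-$. By (\ref{ad2})--(\ref{ad3}), the time slices of the measures $p\,D_xu$ and $p\,e$ are weakly continuous in $t$. Their limits as $t\to\tau-$ have atoms at $\bar x$ of sizes
$$\sum_lP_l\qquad\hbox{and}\qquad-\sum_l\dot x_l(\tau)\,P_l\,.$$
If $\tau<T$, both sums are therefore determined by the values of $p$ at later times, whatever the outgoing waves may be. For two shocks with different speeds, this determines $P_1$ and $P_2$. If $\tau=T$, the terminal condition in (\ref{ad2}) gives the single relation $\sum_lP_l=[\Psi]$, where the jump is taken in the terminal profile.}
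\end{remark}

\noindent{\bf Proof of Proposition~\ref{p:1}.}

\step1 Let $f(u)=u^2/2$, $T=1$ and $U=[0,1]$. Let $\bar u(x)=-2\,{\rm sign}\,x$ for $1+\theta/6<|x|<100$, and $\bar u=0$ elsewhere. Choose smooth functions $k_1,k_2:\R\to[-1,1]$ such that $k_1=0$, $k_2=1$ near $u=0$, while $k_1={\rm sign}\,u$, $k_2=0$ for $|u|\ge1$. Let $g$ be the product of $\omega\,k_1(u)$ with a cutoff equal to $1$ for $|x|\le100$. Let $\Psi$ be the product of $k_2(u)$ with a cutoff equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge10$. Finally, take $\Phi$ independent of $u$, with $\int\Phi\,dx=\omega^2/2$.

All speeds are at most $3$. On the region $|x|\le10$ the solution consists of the three states $a(t)$, $0$, $-a(t)$, where $a(t)=2+\int_0^t\alpha$. They are separated by two shocks with speeds $\pm a(t)/2$, until these meet. Hence
$$
J[\alpha]=\frac12\int_0^1\alpha^2\,dt+\max\{D,0\},\qquad\qquad D\doteq\frac\theta3-\int_0^1(1-t)\,\alpha(t)\,dt .
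$$
Since $\max\{D,0\}\ge\theta D$, we have
$$J[\alpha]~\ge~\frac{\theta^2}6+\frac12\int_0^1\bigl(\alpha(t)-\theta(1-t)\bigr)^2dt .$$
For $\alpha^*(t)=\theta(1-t)$ one finds $D=0$ and $J=\theta^2/6$. Thus $\alpha^*$ is the unique optimal control, and its two shocks meet at $t=1$.

\step2 Across the merged shock, $[\Psi]/[u]=0$. Across the left and right incoming shocks, this ratio equals $-1/a(1)$ and $1/a(1)$ respectively. Consider the combination of the two choices with weights $1-\theta'$ and $\theta'$.

Along each shock one has $\widehat{g_u}=\dot a/a$, so that $p=\mp\theta'/a(t)$. In the two outer states, $p$ is constant along characteristics. It vanishes on all characteristics that do not reach these shocks. The characteristics absorbed by one shock during $[s,s+ds]$ fill an interval of length $a(s)\,ds/2$. Since $g=0$ on the middle state, the integral in (\ref{pmp}) equals
$$\frac{\omega^2}2-2\,\omega\int_t^1\frac{\theta'}{a(s)}\,\frac{a(s)}2\,ds~=~\frac{\omega^2}2-\theta'(1-t)\,\omega .$$
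Its minimum is attained at $\alpha^*(t)$ for a.e.~$t$ if and only if $\theta'=\theta$. \qed

\end{document}
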